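\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\bL{{\mathbf L}} \def\bx{{\mathbf x}} \def\bz{{\mathbf z}}
\def\cX{{\mathcal X}} \def\cW{{\mathcal W}}
\def\rme{{\rm e}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Card}{Card}

\begin{document}

\title[Lang's conjecture and the Subspace Theorem]
{Lang's conjecture on Roth's theorem does not extend to the Subspace Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_1,\ldots,L_d$ be linearly independent real linear forms in $d$ variables.
For almost all such forms, the inequality
$$|L_1(\bx)\cdots L_d(\bx)|\le(\log|\bx|)^{-\kappa}$$
has only finitely many integer solutions when $\kappa>d-1$. Lang's conjecture on
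Roth's theorem predicts the same threshold for algebraic forms when $d=2$.
We prove that the corresponding refinement of the Subspace Theorem is false for
every $d\ge8$, and that any admissible exponent is at least $(d-2)(d-4)/8$.
When $d\ge8$ is a power of $2$, we give counterexamples whose product is
$\gg|\bx|^{-\eps}$ at all nonzero integer points. They yield parallelepipeds
with algebraic vertices whose lattice point remainder is $O(t^\eps)$, but exceeds
the bound $(\log t)^{d-1+\eps}$ of the generic case.
\end{abstract}

\maketitle

\section{Introduction}

Roth's theorem asserts that every irrational real algebraic number $\xi$ satisfies
$q|q\xi-p|>q^{-\eps}$, for any $\eps>0$ and all integers $p,q$ with $q$ large.
By Khintchine's theorem, almost all real numbers satisfy the stronger inequality
$$q\,|q\xi-p|>(\log q)^{-1-\eps}.$$
In 1965, Lang \cite{La} conjectured that algebraic numbers satisfy it as well, on the
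principle that they should obey the same lower bounds as almost all numbers.
We study whether this principle holds in higher dimension.

Let $\bL=(L_1,\ldots,L_d)$ be a system of linearly independent real linear forms in
$d\ge2$ variables. We call $\bL$ \emph{algebraic} if its coefficients are algebraic.
Write $|\bx|$ for the maximum norm and put
$$\Pi(\bx)=|L_1(\bx)\cdots L_d(\bx)|.$$
Schmidt's Subspace Theorem \cite[Chapter VI]{Sc} states that, if $\bL$ is algebraic
and $\eps>0$, then the nonzero integer solutions of $\Pi(\bx)\le|\bx|^{-\eps}$ lie in
finitely many proper subspaces of $\Q^d$. The counterpart of Khintchine's theorem
concerns the inequality
\begin{equation}\label{ineq}
\Pi(\bx)\le(\log|\bx|)^{-\kappa},\quad \bx\in\Z^d,\ |\bx|\ge2.
\end{equation}
For almost all $\bL$, it has finitely many solutions if $\kappa>d-1$ and infinitely
many if $\kappa\le d-1$; see Skriganov \cite{Sk} and Kleinbock and Margulis
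\cite[Theorem 1.11]{KM}.

Let $\kappa(\bL)$ be the supremum of the real numbers $\kappa$ for which the solutions
of \eqref{ineq} do not lie in finitely many proper subspaces of $\Q^d$.
Lang's principle predicts that
\begin{equation}\label{Lang}
\kappa(\bL)\le d-1\quad\hbox{for every algebraic system $\bL$ in $d$ variables}.
\tag{L$_d$}
\end{equation}
For $d=2$ this is Lang's conjecture. For $d\ge3$ we have not seen it displayed as a
separate conjecture, and to our knowledge it has been neither proved nor disproved
for any $d$.

Lang also proposed a logarithmic error term in Vojta's conjecture for arbitrary
varieties. That proposal is known to fail in dimension at least two; see
\cite{LMW} and the discussion in \cite[Section 2]{Pa}. For linear forms, the closest
results we know are those on the Littlewood conjecture. After work of Cassels and
Swinnerton-Dyer \cite{CS} on cubic fields, Peck \cite{Pe} proved that
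$$\liminf_{|\bx|\to+\infty}\,(\log|\bx|)\,\Pi(\bx)<+\infty$$
for the forms $x_0,\ \xi_1x_0-x_1,\ldots,\ \xi_{d-1}x_0-x_{d-1}$, with $x_0\ne0$,
whenever $(1,\xi_1,\ldots,\xi_{d-1})$ is a basis of a real number field of degree
$d\ge3$. Recent refinements of his theorem are given in \cite{BdM,DFH}. For this
product they save the same single factor $\log|\bx|$, which is compatible with
\eqref{Lang}.

We write $A\ll B$, or $B\gg A$, if $A\le CB$ for some constant $C>0$, and $A\asymp B$
if both $A\ll B$ and $A\gg B$ hold. The constants may depend on the system $\bL$ and on
the data used to construct it. Any other dependence is shown by a subscript.

Our first result shows that \eqref{Lang} is false, and that it remains false if
$d-1$ is replaced by any linear function of $d$.

\begin{Theorem}\label{T1}
Let $d\ge9$ be an integer. There exists a system $\bL$ in $d$ variables, with
coefficients in $\Q(\sqrt2,\sqrt3)$, such that
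$$\kappa(\bL)\ge\max\Bigl\{d,\ \frac{(d-2)(d-4)}8\Bigr\}.$$
If $d\equiv1\pmod 4$, there is such a system with $\kappa(\bL)\ge(d^2-1)/8$.
\end{Theorem}

Quadratic growth is what the analogy with Nevanlinna theory suggests. For holomorphic
curves in ${\mathbb P}^{d-1}$, the logarithmic error term in Cartan's theorem has
leading coefficient $d(d-1)/2$; see \cite{Ye}.

Some of the forms of Theorem \ref{T1} vanish at nonzero integer points. One might hope
to save \eqref{Lang} by considering only systems for which the Subspace Theorem holds
with no exceptional subspace. Our second result rules this out, and covers the
dimension $d=8$.

\begin{Theorem}\label{T2}
Let $r\ge3$ be an integer. Put $d=2^r$ and $\kappa_r=(r-1)2^{r-1}$. There exists an
algebraic system $\bL$ in $d$ variables such that, for every $\eps>0$,
\begin{equation}\label{roth}
\Pi(\bx)\gg_\eps|\bx|^{-\eps},\quad \bx\in\Z^d\setminus\{0\},
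\end{equation}
whereas
\begin{equation}\label{small}
\liminf_{|\bx|\to+\infty}\,(\log|\bx|)^{\kappa_r}\,\Pi(\bx)<+\infty
\end{equation}
and $\kappa(\bL)\ge\kappa_r$.
\end{Theorem}

Since $\kappa_r=\frac d2\log_2\frac d2\ge d$, the two theorems disprove \eqref{Lang}
for every $d\ge8$. They do not decide Lang's original conjecture.

Theorem \ref{T2} has an application to lattice points. For a polytope $P$ in $\R^d$
and $t\ge2$, put
$$R_P(t)=\sup_{\bz\in\R^d}\bigl|\Card\bigl((tP+\bz)\cap\Z^d\bigr)-t^d\vol P\bigr|.$$
Skriganov \cite{Sk} proved that this remainder is $O((\log t)^{d-1+\eps})$ for almost
all linear images of a given polytope. For certain algebraic polytopes he deduced the
bound $O(t^\eps)$ from Schmidt's work. We show that the second bound cannot in general
be improved to the first.

\begin{Theorem}\label{T3}
Let $r$, $d$ and $\kappa_r$ be as in Theorem \ref{T2}. There exists a parallelepiped
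$P$ in $\R^d$, whose vertices have algebraic coordinates, such that
$R_P(t)\ll_\eps t^\eps$ for every $\eps>0$, and
$$\limsup_{t\to+\infty}\frac{R_P(t)}{(\log t)^{\kappa_r}}>0.$$
\end{Theorem}

From Peck \cite{Pe} we take the idea of building integer points from units having
nearly equal conjugates. The ratio of two such conjugates is $\rme^Y$, where $Y$ is a
small linear form in logarithms. In \cite{Pe,BdM,DFH}, the saving comes from the term of
first order in the expansion of $\rme^Y$. We choose the coordinates of the integer point
so that one small number $Y$ serves for many forms at once and, in Theorem \ref{T1},
so that these forms vanish to high order at $Y=0$. For example, let
$$u_1=(3+2\sqrt2)^m,\quad u_2=(2+\sqrt3)^n,\quad z=u_1/u_2 .$$
The number $1$ and the coordinates of $u_1u_2$ and $(u_1u_2)^2$ in the basis
$(1,\sqrt2,\sqrt3,\sqrt6)$ form a point of $\Z^9$. At this point, nine fixed independent
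linear forms take the values
$$(u_1u_2)^{\pm1},\quad(u_1u_2)^{\pm2},\quad z^{-2}(z-1)^j,\quad0\le j\le4.$$
Their product is $z^{-10}(z-1)^{10}$, and $|z-1|\ll1/m$ infinitely often.

Sections 2, 3 and 4 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.
The only deep result used is the Subspace Theorem, which is needed for \eqref{roth}.
In Section 5 we discuss the exponent $d(d-1)/2$ and list the questions left open.

\section{Proof of Theorem \ref{T1}}

We begin with two lemmas which will also be used in Section 3. Let $N\subset\R$ be a
Galois number field with Galois group $G$, and let $U$ be an abelian group, written
multiplicatively. Let $\cX$ be a set of $d$ distinct homomorphisms from $U$ to the group
of positive units of $N$. We assume that $g\chi=g\circ\chi$ belongs to $\cX$ for all
$g$ in $G$ and $\chi$ in $\cX$. The group $G$ acts on linear forms over $N$ through
their coefficients.

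\begin{Lemma}\label{forms}
There exist linearly independent linear forms $M_\chi$, $\chi\in\cX$, in $d$ variables
with coefficients in $N$, and a map $u\mapsto\bx(u)$ from $U$ to $\Z^d$, such that
$$g(M_\chi)=M_{g\chi},\quad M_\chi(\bx(u))=\chi(u),\quad g\in G,\ \chi\in\cX,\ u\in U.$$
Moreover,
\begin{equation}\label{height}
|\bx(u)|\asymp\max_{\chi\in\cX}\chi(u).
\end{equation}
\end{Lemma}

\begin{proof}
Using separate variables for the different orbits of $G$, we may assume that $\cX$ is
the orbit of one element $\chi$. Let $E$ be the subfield of $N$ fixed by the stabilizer
of $\chi$. Then $E$ has degree $d$, and $\chi(U)$ lies in its ring of integers. Let
$(b_1,\ldots,b_d)$ be an integral basis of $E$, and let $\bx(u)$ be the vector of
coordinates of $\chi(u)$ in this basis. Put
$$M_{g\chi}(\bx)=g(b_1)x_1+\cdots+g(b_d)x_d,\quad g\in G.$$
This form depends only on $g\chi$, and the two required identities hold. The $d$ forms
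are independent because the discriminant of $E$ is not zero. Their independence
gives \eqref{height}.
\end{proof}

The next lemma allows us to avoid any finite union of subspaces.

\begin{Lemma}\label{avoid}
Let $\bL$ be a system in $d$ variables and let $\kappa>0$. Let $\cW$ be an infinite set
of pairs $(u,w)$ of elements of $U$, for each of which the $d$ numbers $\chi(w)$,
$\chi\in\cX$, are distinct. Assume that, for every fixed integer $j\ge0$, the point
$\bx=\bx(uw^j)$ tends to infinity and satisfies
$$\Pi(\bx)\ll_j(\log|\bx|)^{-\kappa}$$
as $(u,w)$ runs through $\cW$. Then $\kappa(\bL)\ge\kappa$.
\end{Lemma}

\begin{proof}
A nonzero rational linear form can be written as $\sum c_\chi M_\chi$, where the real
numbers $c_\chi$ are not all zero. Its value at $\bx(uw^j)$ is
$$\sum_{\chi\in\cX}c_\chi\,\chi(u)\,\chi(w)^j .$$
The numbers $\chi(w)$ are positive and distinct, so by Rolle's theorem this function of
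$j$ has at most $d-1$ real zeros. Thus a proper subspace of $\Q^d$ contains $\bx(uw^j)$
for at most $d-1$ values of $j$.

Let $\kappa'<\kappa$, and let $k$ proper subspaces be given. For every $(u,w)$ in $\cW$,
one of the points $\bx(uw^j)$ with $0\le j\le k(d-1)$ lies in none of them. For all but
finitely many $(u,w)$, all these points satisfy \eqref{ineq} with the exponent
$\kappa'$. Hence $\kappa(\bL)\ge\kappa'$.
\end{proof}

Now let $A\ne\{(0,0)\}$ be a nonempty finite subset of $\Z^2$, invariant under the
changes of sign $(a,b)\mapsto(\pm a,\pm b)$. For $s$ in $\Z$, let $\ell_s$ be the number
of points of $A$ on the line $a+b=s$. Put
$$\nu(A)=\sum_{s\in\Z}\frac{\ell_s(\ell_s-1)}2 .$$
We assume that $\nu(A)>0$.

\begin{Lemma}\label{lines}
There is a system $\bL$ in $\Card A$ variables, with coefficients in
$\Q(\sqrt2,\sqrt3)$, such that $\kappa(\bL)\ge\nu(A)$.
\end{Lemma}

\begin{proof}
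Take $N=\Q(\sqrt2,\sqrt3)$, $\alpha=3+2\sqrt2$ and $\beta=2+\sqrt3$. The four elements
of $G$ send $(\alpha,\beta)$ to the four pairs $(\alpha^{\pm1},\beta^{\pm1})$. A relation
$\alpha^a\beta^b=1$ therefore implies $\alpha^{2a}=\beta^{2b}=1$, so $\alpha$ and $\beta$
are multiplicatively independent.

Let $U$ be the group of pairs $u=(u_1,u_2)=(\alpha^m,\beta^n)$, with $m,n$ in $\Z$.
Let $\cX$ consist of the homomorphisms
$$\chi_{a,b}(u)=u_1^au_2^b,\quad(a,b)\in A.$$
They are distinct, and $G$ permutes them. Let $M_{a,b}$ be the forms given by
Lemma \ref{forms}. With $Y=\log(u_1/u_2)$, we have
\begin{equation}\label{value}
M_{a,s-a}(\bx(u))=u_2^s\,\rme^{aY}.
\end{equation}

Fix $s$ with $\ell_s\ge1$, and let $a_0<\cdots<a_{\ell_s-1}$ be the first coordinates of
the points of $A$ on the line $a+b=s$. Define
$$L_{s,k}=\sum_{i=0}^k\Bigl(\prod_{0\le h\le k,\ h\ne i}(a_i-a_h)\Bigr)^{-1}M_{a_i,s-a_i},
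\quad0\le k<\ell_s.$$
These forms are obtained from the $M_{a_i,s-a_i}$ by an invertible triangular
transformation. Hence, as $s$ and $k$ vary, they make up a system $\bL$ of $\Card A$
independent forms.

By \eqref{value}, the number $u_2^{-s}L_{s,k}(\bx(u))$ is the divided difference of the
function $a\mapsto\rme^{aY}$ at $a_0,\ldots,a_k$. The mean value theorem for divided
differences gives a real number $a^*$ in $[a_0,a_k]$ such that
$$L_{s,k}(\bx(u))=u_2^s\,\frac{Y^k}{k!}\,\rme^{a^*Y}.$$
Since $A=-A$, we have $\sum_s s\ell_s=0$. The powers of $u_2$ thus cancel in the
product, and
\begin{equation}\label{product}
\Pi(\bx(u))\ll|Y|^{\nu(A)}\quad\hbox{if $|Y|\le1$}.
\end{equation}

By Dirichlet's theorem, there are infinitely many pairs $(m,n)$ of positive integers with
$$|m\log\alpha-n\log\beta|\le\frac{\log\beta}m .$$
Let $\cW$ be the set of the corresponding pairs $(w,w)$, where $w=(\alpha^m,\beta^n)$.
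The numbers $\chi_{a,b}(w)=\alpha^{am}\beta^{bn}$ are distinct. Fix $j\ge0$ and take
$u=w^{j+1}$. As $m$ tends to infinity, we have $|Y|\ll_j1/m$ and $n\asymp m$, and
\eqref{height} gives $\log|\bx(u)|\asymp_j m$. By \eqref{product}, the assumptions of
Lemma \ref{avoid} hold with $\kappa=\nu(A)$.
\end{proof}

To reach every dimension, we add variables one at a time.

\begin{Lemma}\label{pad}
Let $\bL$ be a system in $d$ variables with $\kappa(\bL)>0$. The system
$\bL'=(L_1,\ldots,L_d,x_{d+1})$ in $d+1$ variables satisfies
$\kappa(\bL')\ge\kappa(\bL)$.
\end{Lemma}

\begin{proof}
Let $0<\kappa'<\kappa<\kappa(\bL)$. Consider $k$ hyperplanes of $\Q^{d+1}$, with equations
$$\lambda_i(\bx)+c_ix_{d+1}=0,\quad1\le i\le k,$$
where $\bx=(x_1,\ldots,x_d)$. If $c_i=0$, then $\lambda_i\ne0$. Hence \eqref{ineq} has
arbitrarily large solutions $\bx$ with $\lambda_i(\bx)\ne0$ whenever $c_i=0$. For such a
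solution, each hyperplane contains at most one of the points $(\bx,j)$, $1\le j\le k+1$,
so one of these points lies in none of them. If $|\bx|$ is large, this point has norm
$|\bx|$, and the product of the forms of $\bL'$ at it is at most
$$(k+1)(\log|\bx|)^{-\kappa}\le(\log|\bx|)^{-\kappa'}$$
in absolute value.
\end{proof}

We can now prove the theorem. For $k\ge2$, the set
$$A_k=\{(a,b)\in\Z^2:\ |a|=|b|\le k\}$$
has $d=4k+1$ elements. Of these, $2k+1$ lie on the line $a+b=0$, and each parallel line
contains at most one. Thus
$$\nu(A_k)=k(2k+1)=\frac{d^2-1}8,$$
and Lemma \ref{lines} gives the last assertion of the theorem.

For $d\ge13$, put $k=\lfloor(d-1)/4\rfloor$, so that $k\ge3$ and $4k+1\le d\le4k+4$.
Lemmas \ref{lines} and \ref{pad} give a system in $d$ variables with
$\kappa(\bL)\ge k(2k+1)$, and we have
$$k(2k+1)\ge4k+4\ge d,\quad k(2k+1)\ge\frac{(d-2)(d-4)}8 .$$

For $9\le d\le12$, the maximum in the theorem is equal to $d$. For $d=9,10$ we use
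$A_2$, which has $9$ elements and satisfies $\nu(A_2)=10$. For $d=11,12$ we use
$A=A_2\cup\{(2,0),(-2,0)\}$. This set has $11$ elements, with $\ell_0=5$ and
$\ell_2=\ell_{-2}=2$, so $\nu(A)=12$. The same two lemmas complete the proof of
Theorem \ref{T1}.

\section{Proof of Theorem \ref{T2}}

We first choose the data $N$, $U$ and $\cX$ of Section 2. Let $F$ be a totally real
Galois number field of degree $r$, for instance a subfield of the cyclotomic field of a
prime conductor congruent to $1$ modulo $2r$. Let $\tau_1,\ldots,\tau_r$ be its
automorphisms, $\tau_1$ being the identity.

Let $p$ be a prime number which splits completely in $F$. Choose an integer $\delta$ of
$F$ having valuation $1$ at one prime ideal above $p$ and valuation $0$ at the others.
After adding a large multiple of $p^2$, we may assume that $\delta$ is totally positive.
The valuations above $p$ show that the numbers $\delta_i=\tau_i(\delta)$ are independent
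modulo squares in $F$. Hence
$$N=F(\sqrt{\delta_1},\ldots,\sqrt{\delta_r})$$
is a real Galois number field, and the automorphisms of $N$ over $F$ change the signs of
the $r$ square roots in all possible ways.

Put $K=F(\sqrt\delta)$. Let $U$ be the group of totally positive units of $K$ whose norm
to $F$ is $1$. The unit groups of $K$ and $F$ have ranks $2r-1$ and $r-1$, and every
square of a unit of $F$ is the norm of a unit of $K$. Thus $U$ is free of rank $r$.
For $u=y+z\sqrt\delta$ in $U$, with $y,z$ in $F$, put
$$u_i=\tau_i(y)+\tau_i(z)\sqrt{\delta_i},\quad1\le i\le r.$$
Then $u_1=u$, and the images of $u$ under the $2r$ embeddings of $K$ are the numbers
$u_i^{\pm1}$. Therefore the map
$$\Log u=(\log u_1,\ldots,\log u_r)$$
sends $U$ isomorphically onto a lattice in $\R^r$.

For $e=(e_1,\ldots,e_r)$ in $\{\pm1\}^r$, set
$$\chi_e(u)=u_1^{e_1}\cdots u_r^{e_r}.$$
These $d=2^r$ homomorphisms are distinct. Every $g$ in $G$ satisfies
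$g(u_i)=u_{\pi(i)}^{\pm1}$, where the permutation $\pi$ and the signs depend only on $g$,
and all changes of sign occur with $\pi$ the identity. Thus $G$ permutes the $\chi_e$
transitively. We let $G$ act accordingly on $\{\pm1\}^r$, and we denote by $M_e$ the
forms given by Lemma \ref{forms}.

If $u\ne1$, then $u_1,\ldots,u_r$ are multiplicatively independent. Indeed, changing the
sign of $\sqrt{\delta_i}$ alone in a relation $u_1^{a_1}\cdots u_r^{a_r}=1$ gives
$u_i^{2a_i}=1$, whence $a_i=0$. In particular, the numbers $\chi_e(u)$ are distinct
when $u\ne1$.

Fix a prime number $q>d$.

\begin{Lemma}\label{units}
There exist $\omega$ in $U\setminus U^q$ and infinitely many $w$ in $\omega U^q$ such that
\begin{equation}\label{wall}
|\log w_1|\ll|\Log w|^{-(r-1)}.
\end{equation}
The positive real number $\theta=\omega^{-2/q}$ has degree $q$ over $N$.
\end{Lemma}

\begin{proof}
Let $\Delta$ be the covolume of $\Log U$. For every large $T$, Minkowski's theorem gives
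$w\ne1$ in $U$ with
$$|\log w_1|\le\Delta T^{-(r-1)},\quad|\log w_i|\le T,\quad2\le i\le r.$$
Any root of $w$ lying in $U$ satisfies the same inequalities, so we may assume that $w$
is not in $U^q$. Since $|\Log w|\le T$, we have \eqref{wall}. Since $\log w_1\ne0$, we
obtain infinitely many distinct $w$ as $T$ tends to infinity. The group $U/U^q$ is
finite, hence infinitely many of them lie in one nontrivial coset $\omega U^q$.

As $q$ is prime, the polynomial $X^q-\omega^{-2}$ is irreducible over $N$ unless
$\omega^{-2}$ is a $q$-th power in $N$. Suppose that it is. Taking norms from $N$ to $K$,
we see that $\omega^{-2^r}$ is a $q$-th power in $K$. Since $q$ is odd, it follows that
$\omega=\gamma^q$ for some $\gamma$ in $K$. The number $\gamma$ is a totally positive
unit. Its norm to $F$ is a real $q$-th root of unity, hence is $1$. Thus $\gamma$ is in
$U$, which contradicts the choice of $\omega$.
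\end{proof}

We define the system $\bL=(L_e)$ by
\begin{equation}\label{defL}
L_{(-1,f)}=M_{(-1,f)},\quad L_{(1,f)}=M_{(1,f)}-\theta M_{(-1,f)},
\quad f\in\{\pm1\}^{r-1}.
\end{equation}
These $d$ forms are independent and have real algebraic coefficients.

\begin{Lemma}\label{upper}
The system $\bL$ satisfies \eqref{small} and $\kappa(\bL)\ge\kappa_r$.
\end{Lemma}

\begin{proof}
For $v$ in $U$, we have
$$L_{(-1,f)}(\bx(v))=\chi_{(-1,f)}(v),\quad
L_{(1,f)}(\bx(v))=\chi_{(1,f)}(v)\,(1-\theta v_1^{-2}).$$
The product of all the $\chi_e(v)$ is $1$. Hence
\begin{equation}\label{exact}
\Pi(\bx(v))=|1-\theta v_1^{-2}|^{d/2}.
\end{equation}

Let $\cW$ be the set of pairs $(u,w)$, where $w$ is as in Lemma \ref{units} and $u$ is
defined by $w=\omega u^q$. Fix $j\ge0$ and put $v=uw^j$. Then
$$\Log v=\Bigl(j+\frac1q\Bigr)\Log w-\frac1q\Log\omega .$$
The first coordinate of this equality gives
$$\theta v_1^{-2}=\exp\Bigl(-2\Bigl(j+\frac1q\Bigr)\log w_1\Bigr).$$
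As $(u,w)$ runs through $\cW$, the norm $|\Log w|$ tends to infinity. So \eqref{wall}
and \eqref{exact} yield
$$\Pi(\bx(v))\ll_j|\Log w|^{-(r-1)d/2}=|\Log w|^{-\kappa_r},$$
while \eqref{height} yields
$$\log|\bx(v)|=\sum_{i=1}^r|\log v_i|+O(1)\asymp_j|\Log w|.$$
Taking $j=0$, we get \eqref{small}. The numbers $\chi_e(w)$ are distinct since $w\ne1$,
so Lemma \ref{avoid} gives $\kappa(\bL)\ge\kappa_r$.
\end{proof}

It remains to prove \eqref{roth}. Here we use the large degree of $\theta$.

\begin{Lemma}\label{bases}
Let $S$ be a subspace of $\Q^d$ of dimension $s\ge1$. There is a subset $B$ of
$\{\pm1\}^r$ with $s$ elements such that, for every $g$ in $G$, the restrictions to $S$
of the forms $L_e$, $e\in gB$, are linearly independent over $\R$.
\end{Lemma}

\begin{proof}
Let $(\bz_1,\ldots,\bz_s)$ be a basis of $S$. The matrix $(M_e(\bz_i))$ has rank $s$,
since the $d$ forms $M_e$ are independent. Choose $B$ with $s$ elements such that
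$$D=\det(M_e(\bz_i))_{e\in B,\,1\le i\le s}\ne0.$$
The points $\bz_i$ are rational, so Lemma \ref{forms} gives
$$\det(M_e(\bz_i))_{e\in gB,\,1\le i\le s}=\pm g(D)\ne0,\quad g\in G.$$
By \eqref{defL}, the determinant $\det(L_e(\bz_i))_{e\in gB,\,1\le i\le s}$ is the value
at $\theta$ of a polynomial with coefficients in $N$, of degree at most $s<q$, whose
constant term is $\pm g(D)$. By Lemma \ref{units}, this value is not zero.
\end{proof}

Let $\eps>0$. We prove by induction on $s$ that, for every subspace $S$ of $\Q^d$ of
dimension $s$,
\begin{equation}\label{induct}
\Pi(\bx)\gg_{S,\eps}|\bx|^{-\eps},\quad\bx\in S\cap\Z^d,\ \bx\ne0.
\end{equation}
There is nothing to prove for $s=0$. Let $s\ge1$, and let $B$ be given by
Lemma \ref{bases}. Identify $S\cap\Z^d$ with $\Z^s$ by means of a basis, and apply the
Subspace Theorem to the forms $L_e$, $e\in gB$, for each $g$ in $G$. (For $s=1$ its
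conclusion is trivial.) We find that, outside finitely many proper subspaces of $S$,
the points of $S\cap\Z^d$ satisfy
$$\prod_{e\in gB}|L_e(\bx)|\gg_{S,\eps}|\bx|^{-\eps s/d},\quad g\in G.$$
Since $G$ is transitive, every $e$ belongs to $gB$ for exactly $(s/d)\Card G$ elements
$g$. Multiplying these inequalities over $g$, we obtain \eqref{induct} outside the
exceptional subspaces. On each of these, it follows from the induction hypothesis.
The case $S=\Q^d$ is \eqref{roth}, and Theorem \ref{T2} is established.

\section{Proof of Theorem \ref{T3}}

Let $L_1,\ldots,L_d$ be the forms of Theorem \ref{T2}, and let ${\mathbf l}_i\in\R^d$ be
the vector of coefficients of $L_i$. The parallelepiped
$$P=\{y_1{\mathbf l}_1+\cdots+y_d{\mathbf l}_d:\ |y_i|\le1/2,\ 1\le i\le d\}$$
is symmetric about the origin, and its vertices have algebraic coordinates.
By \eqref{roth} with $\eps=1/2$, we have
\begin{equation}\label{range}
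|\bx|^{1/2-d}\ll|L_i(\bx)|\ll|\bx|,\quad\bx\in\Z^d\setminus\{0\},\ 1\le i\le d.
\end{equation}
At these points, the Fourier transform of the indicator function of $tP$ is
\begin{equation}\label{fourier}
\widehat{1_{tP}}(\bx)=\vol P\ \prod_{i=1}^d\frac{\sin(\pi tL_i(\bx))}{\pi L_i(\bx)} .
\end{equation}

We begin with the lower bound. The periodic function
$$\bz\mapsto\Card\bigl((tP+\bz)\cap\Z^d\bigr)=\sum_{{\mathbf m}\in\Z^d}1_{tP}(\bz-{\mathbf m})$$
has Fourier coefficients $\widehat{1_{tP}}(\bx)$. Consequently,
\begin{equation}\label{coeff}
R_P(t)\ge|\widehat{1_{tP}}(\bx)|,\quad\bx\in\Z^d\setminus\{0\}.
\end{equation}
By \eqref{small}, there are arbitrarily large integer points $\bx$ with
$\Pi(\bx)\ll(\log|\bx|)^{-\kappa_r}$. Take one, and put $T=|\bx|^d$. By \eqref{range},
we may assume that $T|L_i(\bx)|\ge1$ for every $i$.

As $t$ runs through $[T,2T]$, the number $tL_i(\bx)$ runs through an interval covered by
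at most $2T|L_i(\bx)|$ intervals of length $1$. The set of those $t$ for which
$tL_i(\bx)$ is within $1/(8d)$ of an integer therefore has measure at most $T/(2d)$.
Hence some $t$ in $[T,2T]$ satisfies
$$|\sin(\pi tL_i(\bx))|\ge\frac1{4d},\quad1\le i\le d.$$
For this $t$, we deduce from \eqref{fourier} and \eqref{coeff} that
$$R_P(t)\gg\frac1{\Pi(\bx)}\gg(\log|\bx|)^{\kappa_r}\gg(\log t)^{\kappa_r}.$$

The upper bound follows from \eqref{roth} by a standard argument, of the kind used in
\cite{Sk}. We give the details.

\begin{Lemma}\label{sum}
For $\eps>0$ and $H\ge2$, we have
$$\sum_{\bx\in\Z^d,\ 0<|\bx|\le H}\frac1{\Pi(\bx)}\ll_\eps H^\eps.$$
\end{Lemma}

\begin{proof}
Let $\mu$ be the minimum of $\Pi$ on the nonzero integer points of norm at most $2H$.
By \eqref{roth}, we have $\mu\gg_\eps H^{-\eps/2}$. By \eqref{range}, the points of the
sum fall into $O((\log H)^d)$ classes, each defined by inequalities
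$$2^{k_i-1}<|L_i(\bx)|\le2^{k_i},\quad1\le i\le d,$$
with $k_1,\ldots,k_d$ in $\Z$.

Consider a nonempty class and put $W=2^{k_1+\cdots+k_d}$, so that $W\ge\mu$. Cut each
side of the box $\prod_i[-2^{k_i},2^{k_i}]$ into $J=\lfloor2(W/\mu)^{1/d}\rfloor+1$ equal
parts. If two distinct points $\bx,\bx'$ of the class had their images under $\bL$ in the
same small box, we would have $\Pi(\bx-\bx')\le2^dW/J^d<\mu$, which is impossible. Thus
the class has at most $J^d\le3^dW/\mu$ points. Each of them contributes at most $2^d/W$
to the sum, which is therefore $\ll(\log H)^d/\mu$.
\end{proof}

Let $\phi\ge0$ be a smooth function with support in $P$ and integral $1$. For $t\ge2$,
put $\rho=t^{1-d}$ and $\phi_\rho(\bz)=\rho^{-d}\phi(\bz/\rho)$. Since $P$ is convex and
symmetric,
$$1_{(t-\rho)P}*\phi_\rho\le1_{tP}\le1_{(t+\rho)P}*\phi_\rho .$$
We apply the Poisson summation formula to the translates of the two outer functions.
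The terms $\bx=0$ are equal to $t^d\vol P+O(1)$. For the other terms we use
\eqref{fourier} and the bound $|\widehat\phi(\bz)|\ll\min\{1,|\bz|^{-1}\}$.
For $0<\eps<1$, Lemma \ref{sum} then gives
$$R_P(t)\ll1+\sum_{\bx\ne0}\frac{\min\{1,(\rho|\bx|)^{-1}\}}{\Pi(\bx)}
\ll_\eps\sum_{k\ge0}2^{-k}\Bigl(\frac{2^k}\rho\Bigr)^{\eps}\ll_\eps t^{(d-1)\eps}.$$
As $\eps$ is arbitrarily small, this proves Theorem \ref{T3}.

\section{Additional remarks}

Theorem \ref{T1} differs asymptotically by a factor $4$ from the exponent $d(d-1)/2$ of
Nevanlinna theory. The following observation suggests that the latter cannot be lowered.
Let $\xi$ be an irrational real algebraic number and let $\lambda>0$. Suppose that
$q|q\xi-p|\le(\log q)^{-\lambda}$ for infinitely many fractions $p/q$. The numbers
$q^{d-1-j}(q\xi-p)^j$, $0\le j<d$, are the values of an algebraic system $\bL$ at the
point $(q^{d-1},q^{d-2}p,\ldots,p^{d-1})$, and any $d$ of these points are independent.
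Hence $\kappa(\bL)\ge\lambda d(d-1)/2$. However, we know of no algebraic number for which
this hypothesis has been proved, for any $\lambda>0$. The observation also shows that the
bound $\kappa(\bL)\le d(d-1)/2$, for all algebraic systems in any one dimension, would
imply Lang's conjecture.

The exponent $d(d-1)/2$ is easily reached if a prime number $p$ is allowed, by raising a
unit to the power $p^s$ as in \cite{dMT,BdM}. Choose $k\ge1$ with
$(3+2\sqrt2)^k\equiv1\pmod p$, and write $(3+2\sqrt2)^{kp^s}=y+z\sqrt2$. Then $p^s$
divides $z$. At the point $\bx=(y^{d-1},y^{d-2}z,\ldots,z^{d-1})$, an algebraic system
takes the values $(y+z\sqrt2)^{d-1-j}(y-z\sqrt2)^j$, $0\le j<d$, whose product is $1$.
With the usual $p$-adic absolute value, we get
$$\Pi(\bx)\,|x_1\cdots x_d|_p\le p^{-sd(d-1)/2}\ll_p(\log|\bx|)^{-d(d-1)/2}.$$
Our theorems, by contrast, use only the ordinary absolute value.

Several questions remain. We do not know whether \eqref{Lang} holds for $2\le d\le7$,
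nor whether $\kappa(\bL)$ is finite for every algebraic system. We also do not know
whether a system satisfying \eqref{roth} can have an exponent of larger order than
$d\log d$. The points we construct lie on a proper algebraic subvariety, so our results
do not address the weaker form of \eqref{Lang} in which nonlinear exceptional sets are
allowed. Finally, our systems are not of the special shape
$x_0,\ \xi_1x_0-x_1,\ldots,\ \xi_{d-1}x_0-x_{d-1}$, for which the bound $d-1$ may still
be correct.

\end{document}
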